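# Two-Party Quantum Communication: Impact of Prior Entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two parties who compute a Boolean function of their $n$-bit inputs by exchanging qubits, and we ask how much communication a shared entangled state can save. We show that the saving can be exponential, even for a total function. With entanglement, our function is computed from one classical message of $O(\log^2 n)$ bits per party. Without entanglement, it requires $n^{\Omega(1)}$ qubits, for any number of rounds and any amount of public randomness. The function asks whether a sequence of matrix products is periodic, where each party holds one factor of each product. The protocol treats the basis states of the shared register as time slots and codes across them. The converse rests on a mixing inequality for special linear groups, which shows that small registers cannot exploit the relations used by the protocol. We also extend the converse to protocols with $n^{1-\epsilon}$ qubits of entanglement, so Newman's theorem has no analogue for entanglement.

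## I. Introduction

Shared randomness has a small and well understood effect on communication complexity. By Newman's theorem [2], it saves at most $O(\log n)$ bits for a function of $n$-bit inputs. The corresponding question for quantum communication [3] arose when shared entanglement was added to the model [4]: can entanglement save much more than this? The question appears among the open problems in [5].

Several exponential separations are known, but each weakens the unassisted protocol or replaces the function by a relation. The lower bound in [6] is for simultaneous messages, and the one in [7] is for classical protocols. Those in [8] are for partial functions, against protocols with classical or restricted communication. The lower bound in [9] does hold against two-way quantum protocols, but it concerns a relation with many valid outputs. For functions, the obstacle is that the standard lower bounds on two-way quantum communication remain valid with entanglement [10]–[12], so they cannot separate the two models. We give an exponential separation for a total Boolean function, with no restriction on the unassisted protocol.

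Our protocol resembles a scheme of Issa, Fong and Avestimehr [1] for two-hop interference channels. There, no fixed choice of relay coefficients gives any gain, and neither does time-sharing between such choices. A gain appears when different choices null different end-to-end links and one *codes across* them. A similar contrast appears here. A public coin selects one slot, in which the parties run one strategy, so it amounts to time-sharing. A maximally entangled state supplies the same slots, but it also lets each party apply a matrix across them.

We study a problem about two hops. Alice holds matrices $r_p$ and Bob holds matrices $t_p$, for $p\in\mathbb F_2^k$. They must decide whether the end-to-end gain $t_p^{-1}r_p$ has a nonzero period. Each party associates a permutation of the slots with each shift of $p$. The correlation between two such permutations is nulled unless both come from the same shift and that shift is a period. One permutation tests only one candidate, but coding across all of them gives a linear equation for the period, as in Simon's algorithm [13].

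For the converse, we show that a short unassisted protocol reveals little about the part of an input that is relevant to a typical shift. These parts are strongly dependent, since $k$ of them determine all the others. We prove that bounded *scalar* functions of them are nevertheless almost independent. Nulling enters here too. We use $k$ perturbations of the input, each invisible to half of the shifts, which together eliminate every shift but one. The remaining expression is then reduced one order at a time. The passage from scalars to matrices costs a power of the dimension, and this is the only step that distinguishes assisted from unassisted protocols.

Finally, by enlarging the underlying field, we extend the converse to protocols with an almost linear amount of entanglement.

**Other Related Works.** A black-box analogue of Newman's theorem was ruled out in [17]. An assisted protocol of cost $c$ can be simulated with $2^{O(c)}$ classical bits and public coins [18], so the gap is at most exponential.

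Several steps of our converse are adapted from earlier work. The cut-and-paste step is due to Jain, Radhakrishnan and Sen [14]. It was applied to a disjunction of equalities in [15], [16], where the lower bounds also hold with entanglement. Our mixing inequality uses the box inequality of [20] and the symmetry argument of [21], [22]. The latter is applied to the sign obstruction behind the Mermin–Peres square [23]. The use of groups without small representations follows [24], [25].

One-way protocols for subgroup membership were studied in [19]. We also recall two recent announcements, whose details we have not been able to verify. One separates assisted from unassisted *one-way* communication by means of small subgroups, and is close in spirit to our protocol. The other separates quantum from classical communication for a total function. We use neither, and we claim no priority for those two statements.

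Section II gives the model and the results. Section III proves the separation, and Section IV treats limited entanglement. The supporting lemmas are proved in the appendices.

## II. Communication Model & Statement of Main Results

Alice holds $r$ and Bob holds $t$. They wish to compute $F(r,t)\in\{0,1\}$ with error probability at most $1/3$ on every input. All registers are finite-dimensional, and logarithms are to base 2.

**Definition 1.** A *$(c,e)$-protocol* consists of the following.

1. Public coins, and a shared pure state $\theta$ of Schmidt rank at most $2^e$. Both are independent of the inputs.
2. A sequence of $c$ rounds, with an order of speakers that is independent of the inputs. In each round, the speaker applies an isometry that may depend on the speaker's input, and sends one qubit.
3. A final measurement by Bob, which may depend on $t$ and gives the output.

Let $Q_e(F)$ be the least $c$ for which a $(c,e)$-protocol computes $F$. Then $Q(F)=Q_0(F)$ is the two-way quantum communication complexity with public coins and no entanglement.

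**Definition 2.** In an *assisted simultaneous protocol*, the parties share an arbitrary state. Each sends one classical message to a referee, who sees nothing else and gives the output. Let $R^{\parallel,*}(F)$ be the least message length with which $F$ can be computed in this way.

Bob can act as the referee, so $R^{\parallel,*}$ also upper bounds the assisted one-way and two-way complexities.

**Definition 3.** Let $k\ge2$ and let $\ell$ be odd. Put
$$m=2^k,\qquad M=m-1,\qquad q=2^\ell,\qquad N=2\cdot6^{k-1},\qquad G=\mathrm{SL}_N(\mathbb F_q).$$
For $r,t\in G^m$, with coordinates indexed by $\mathbb F_2^k$, define the subspace of periods
$$\mathcal K(r,t)=\{s\in\mathbb F_2^k:\ t_{p+s}^{-1}r_{p+s}=t_p^{-1}r_p\text{ for all }p\}.$$
The function $\mathrm{PER}_{k,\ell}(r,t)$ equals 1 if $\mathcal K(r,t)\ne\{0\}$, and 0 otherwise.

Each input has
$$n=mN^2\ell=72^k\ell/9 \tag{1}$$
bits. A matrix whose determinant is not 1 is read as the identity, so the function is defined on all pairs of $n$-bit strings.

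**Theorem 1.** *Let $F=\mathrm{PER}_{k,\ell}$ with $\ell=4^k+1$. For all sufficiently large $k$,*
$$R^{\parallel,*}(F)\le k(k+2)=O(\log^2n),\qquad Q(F)\ge \frac{2^{k/5}}{30}\ge\frac{n^{1/41}}{30}.$$

**Theorem 2.** *Fix $0<\epsilon<1$. Let $F=\mathrm{PER}_{k,\ell}$, where $\ell$ is the least odd integer with $\ell\ge288^{k/\epsilon}$. Then $F$ has an assisted simultaneous protocol with $O(\log^2n)$ bits of communication and $O(n\log n)$ qubits of entanglement. For all sufficiently large $k$ and all $e\le n^{1-\epsilon}$,*
$$Q_e(F)\ge\frac{n^{\epsilon/82}}{30}.$$

**Remark 1.** Newman's theorem reduces public randomness to $O(\log n)$ bits at essentially no cost in communication. By Theorem 2, reducing entanglement even to $n^{1-\epsilon}$ qubits can raise the communication from polylogarithmic to polynomial. This holds however the shared state and the protocol are redesigned.

**Remark 2.** Apart from textbook facts, the proofs use one external theorem, Gluck's character bound. It is stated as Proposition 2 in Appendix C.

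## III. Period Detection with and without Entanglement

For $s\ne0$, let
$$H_s=\{h\in G^m:\ h_{p+s}=h_p\text{ for all }p\}.$$
This is a subgroup of $G^m$, and
$$s\in\mathcal K(r,t)\iff rH_s=tH_s\iff r_{p+s}r_p^{-1}=t_{p+s}t_p^{-1}\text{ for all }p. \tag{2}$$

### A. Achievability Proof of Theorem 1

The protocol works for all $k$ and $\ell$. Let $\Gamma$ be the group of permutations of $\mathbb F_2^k\times G$ of the form $(p,g)\mapsto(p+s,y_pg)$, where $s\in\mathbb F_2^k$ and $y\in G^m$. Its $m|G|^m$ elements are the slots. The parties share
$$|\Phi\rangle=|\Gamma|^{-1/2}\sum_{\gamma\in\Gamma}|\gamma\rangle|\gamma\rangle .$$
Let $\mathbf R(\gamma)$ be the permutation matrix of left multiplication by $\gamma$. Then
$$\langle\Phi|\mathbf R(\gamma)\otimes\mathbf R(\gamma')|\Phi\rangle=\mathbf 1[\gamma=\gamma']. \tag{3}$$

**Phase 1 (nulling).** For $s\in\mathbb F_2^k$, define $\varphi_r(s)\in\Gamma$ by
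$$\varphi_r(s)(p,g)=(p+s,\ r_{p+s}r_p^{-1}g).$$
We have $\varphi_r(s)\varphi_r(s')=\varphi_r(s+s')$. Alice chooses the matrices $\mathbf A_s=\mathbf R(\varphi_r(s))$, and Bob chooses $\mathbf B_s=\mathbf R(\varphi_t(s))$. By (2) and (3),
$$\langle\Phi|\mathbf A_s\otimes\mathbf B_{s'}|\Phi\rangle=\mathbf 1[s=s'\in\mathcal K], \tag{4}$$
where $\mathcal K=\mathcal K(r,t)$.

**Phase 2 (coding across shifts).** The map $s\mapsto\mathbf A_s$ is a unitary representation of $\mathbb F_2^k$. Hence the operators
$$\frac1m\sum_s(-1)^{a\cdot s}\mathbf A_s,\qquad a\in\mathbb F_2^k,$$
form a projective measurement. Alice performs it and sends the outcome $a$. Bob does the same with the $\mathbf B_s$ and sends $b$. By (4),
$$\Pr(a,b)=\frac1{m^2}\sum_{s\in\mathcal K}(-1)^{(a+b)\cdot s}=\frac{|\mathcal K|}{m^2}\,\mathbf 1[a+b\in\mathcal K^\perp].$$
Thus $a+b$ is uniform on $\mathcal K^\perp$.

**Phase 3 (decoding).** The parties do this in parallel on $k+2$ copies of $|\Phi\rangle$. The referee outputs 0 exactly when the $k+2$ sums span $\mathbb F_2^k$.

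If $\mathcal K\ne\{0\}$, the sums never span. If $\mathcal K=\{0\}$, a union bound over hyperplanes shows that they fail to span with probability at most $2^k2^{-(k+2)}=1/4$.

Each party sends $k(k+2)$ bits. Since $\log|\Gamma|\le k+n$, each holds at most $(k+2)(k+n)$ entangled qubits. ∎

**Remark 3.** Measuring $|\Phi\rangle$ in the standard basis selects one slot and produces a public coin. The converse allows public coins, so the gain comes from the linear combinations across slots in Phase 2.

### B. Converse Proof of Theorem 1

We keep the entanglement parameter $e$ for use in Section IV. Throughout this subsection, assume
$$k\ge k_0,\qquad \ell\ge m^2,\qquad 0\le e\le\ell/m^2,\qquad 1\le c\le m^{1/5}, \tag{5}$$
where $k_0$ is a sufficiently large absolute constant.

Fix a $(c,e)$-protocol. Let $\pi_0$ be its probability of output 1 when $r$ and $t$ are independent and uniform on $G^m$. For $s\ne0$, let $\pi_s$ be that probability when $r$ is uniform and $t$ is uniform on $rH_s$.

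**Lemma 1.** *Under (5),*
$$\frac1M\sum_{s\ne0}|\pi_s-\pi_0|\le16\,c^{5/4}M^{-1/4}.$$

We first derive the theorem from this lemma. Suppose the protocol computes $\mathrm{PER}_{k,\ell}$. By (2), $\pi_s\ge2/3$ for every $s\neq0$. Independent inputs have a nonzero period with probability at most $M|G|^{-m/2}\le1/12$, so $\pi_0\le5/12$.

Lemma 1 now gives $16c^{5/4}M^{-1/4}\ge1/4$, and hence $c\ge64^{-4/5}M^{1/5}\ge m^{1/5}/30$. This conclusion is trivial if $c>m^{1/5}$, and a protocol with $c=0$ can be padded to $c=1$. Therefore
$$Q_e(\mathrm{PER}_{k,\ell})\ge 2^{k/5}/30\quad\text{whenever } k\ge k_0,\ \ \ell\ge4^k,\ \ e\le\ell/4^k. \tag{6}$$
For $\ell=4^k+1$, equation (1) gives $n\le288^k\le2^{8.2k}$. Taking $e=0$ proves Theorem 1.

It remains to prove Lemma 1. By the triangle inequality, we may fix the public coins.

#### 1) Information revealed about a typical coset

Let $\psi_j(r,t)$ be the joint state after round $j$. Give Bob a register holding a uniform superposition of his inputs, and let $\rho_r$ be his reduced state in
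$$|G|^{-m/2}\sum_t\psi_j(r,t)\otimes|t\rangle. \tag{7}$$
The following lemma is proved in Appendix A.

**Lemma 2.** *For each $j\le c$ there is an operator $\Omega\succeq0$, independent of $r$, such that*
$$\rho_r\preceq\Omega\ \text{ for all }r,\qquad \operatorname{tr}\Omega\le4^c,\qquad\operatorname{rank}\Omega\le2^{c+e}.$$

The next lemma is the main ingredient of the converse. It is proved in Appendix C.

**Lemma 3.** *For each $s\ne0$, let $f_s:G^m\to\mathbb C$ satisfy $|f_s|\le1$ and be constant on every coset $rH_s$. Suppose that one of these functions is real and has mean zero. Then*
$$\Big|\mathbb E_r\prod_{s\ne0}f_s(r)\Big|\le\eta:=\big(C_0k/\sqrt q\big)^{1/m},$$
*where $C_0$ is an absolute constant.*

Put $\rho_{r,s}=\mathbb E_{h\in H_s}\rho_{rh}$ and $\bar\rho=\mathbb E_r\rho_r$.

**Lemma 4.** *Under (5),*
$$\frac1M\sum_{s\ne0}\mathbb E_r\|\rho_{r,s}-\bar\rho\|_1\le8\sqrt{c/M}.$$

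*Proof.* We work on the support of $\Omega$, of dimension $D\le2^{c+e}$, in a basis that diagonalizes $\Omega$. Choose a Hermitian $O_s(r)$ of norm at most 1, depending only on $rH_s$, such that
$$\operatorname{tr}\big[O_s(r)(\rho_{r,s}-\bar\rho)\big]=\|\rho_{r,s}-\bar\rho\|_1.$$
Let $b_s=(O_s-\mathbb EO_s)/2$ and $\mathbf b=\sum_{s\ne0}b_s$. Each $b_s$ has mean zero and norm at most 1. Then
$$\sum_{s\ne0}\mathbb E\|\rho_{r,s}-\bar\rho\|_1\overset{(a)}=2\,\mathbb E\operatorname{tr}[\rho_r\mathbf b(r)]\overset{(b)}\le2\big(\mathbb E\operatorname{tr}[\rho_r\mathbf b(r)^{2c}]\big)^{\frac1{2c}}\overset{(c)}\le2\big(\mathbb E\operatorname{tr}[\Omega\,\mathbf b(r)^{2c}]\big)^{\frac1{2c}}, \tag{8}$$
where

- (a) holds because $O_s$ is constant on cosets of $H_s$;
- (b) is Jensen's inequality;
- (c) follows from Lemma 2 and $\mathbf b(r)^{2c}\succeq0$.

Expand $\mathbf b^{2c}$ into words $b_{s_1}\cdots b_{s_{2c}}$. A word in which every letter is repeated uses at most $c$ letters. There are at most $\binom Mc c^{2c}\le(3Mc)^c$ such words, and each contributes at most $\operatorname{tr}\Omega\le 4^c$.

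Now take a word in which some letter $s^*$ occurs exactly once. Each diagonal entry of the word is a sum of at most $D^{2c}$ products of matrix entries. In each product, group the factors by letter, and split the single entry of $b_{s^*}$ into real and imaginary parts. Lemma 3 bounds the modulus of the expected product by $2\eta$. Hence
$$\mathbb E\operatorname{tr}[\Omega\,\mathbf b^{2c}]\le4^c\big[(3Mc)^c+2\eta(MD)^{2c}\big]. \tag{9}$$

The logarithm of $2\eta(MD)^{2c}$ is at most
$$\Big[1+\frac{\log(C_0k)}m+2c(k+c)\Big]+2ce-\frac\ell{2m}.$$
By (5), the bracket is at most $m/4\le\ell/(4m)$, and $2ce\le2\ell m^{-9/5}\le\ell/(4m)$. Thus $2\eta(MD)^{2c}\le1$, and (9) is at most $(16Mc)^c$. Substituting in (8) proves the lemma. ∎

#### 2) From independent inputs to equal cosets

Fix $s\ne0$. For cosets $x,y\in G^m/H_s$, define
$$\Psi_j^{x,y}=\frac1{|H_s|}\sum_{r\in x,\ t\in y}|r\rangle\otimes\psi_j(r,t)\otimes|t\rangle .$$
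The first register belongs to Alice and the last to Bob. Let $\sigma_j^{x,y}$ be Bob's reduced state and let $\tau_j^{x,y}$ be Alice's. Let $\pi(x,y)$ be the probability of output 1 when $r\in x$ and $t\in y$ are independent and uniform.

We use the following form of the cut-and-paste argument of [14]. A proof is included in Appendix B.

**Lemma 5.** *For any cosets $x,y,x_0,y_0$, put*
$$\alpha_j=\|\sigma_j^{x,y_0}-\sigma_j^{x_0,y_0}\|_1^{1/2},\qquad\beta_j=\|\tau_j^{x_0,y}-\tau_j^{x_0,y_0}\|_1^{1/2}.$$
*Then $|\pi(x,y)-\pi(x_0,y)|\le2\sum_{j=1}^c(\alpha_j+\beta_j)$.*

Choose $x,x_0,y_0$ independently and uniformly, and set $y=x$. Then $\mathbb E\,\pi(x,x)=\pi_s$ and $\mathbb E\,\pi(x_0,x)=\pi_0$.

Measuring the coset of $t$ in Bob's input register maps $\rho_{r,s}$ to $\mathbb E_{y_0}\sigma_j^{rH_s,\,y_0}$. The terms of this average lie in orthogonal blocks indexed by $y_0$. A measurement does not increase trace distance, so the triangle inequality gives
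$$\mathbb E\,\alpha_j^2\le2\,\mathbb E_r\|\rho_{r,s}-\bar\rho\|_1 .$$

Now average over $s\neq 0$ as well. Lemma 4 and Jensen's inequality give $\mathbb E\,\alpha_j\le4(c/M)^{1/4}$. Exchanging the parties gives the same bound for $\beta_j$, since $y,x_0,y_0$ are also independent and uniform. By Lemma 5,
$$\frac1M\sum_{s\ne0}|\pi_s-\pi_0|\le2c\cdot8(c/M)^{1/4},$$
which is Lemma 1. ∎

## IV. Period Detection with Limited Entanglement

Let $\ell$ be as in Theorem 2. By (1),
$$288^{k/\epsilon}\le n\le288^{2k/\epsilon}. \tag{10}$$

### A. Achievability Proof of Theorem 2

By (10), $k=O(\log n)$. The protocol of Section III-A therefore uses $O(\log^2n)$ bits of communication and $O(n\log n)$ qubits of entanglement. ∎

### B. Converse Proof of Theorem 2

We have $\ell\ge4^k$. By (1) and (10),
$$\ell/4^k=9n/288^k\ge n^{1-\epsilon}.$$
Hence (6) applies to every $e\le n^{1-\epsilon}$. The upper bound in (10) gives $2^{k/5}\ge n^{\epsilon/82}$. ∎

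## V. Conclusion

We showed that prior entanglement can reduce the two-way quantum communication complexity of a total Boolean function from polynomial to polylogarithmic. The assisted protocol needs only simultaneous classical messages, and the lower bound survives $n^{1-\epsilon}$ qubits of entanglement.

Three quantitative questions remain. We have not optimized the exponent $1/41$, and we do not know whether such a separation can have a linear lower bound. We also do not know whether the assisted cost can be lowered to $O(\log n)$. Finally, our protocol uses $O(n\log n)$ entangled qubits, and we leave open whether some function needs superpolynomially many.

## Appendix A: Proof of Lemma 2

We use the decomposition of Yao [3] and Kremer [27]. After $j$ rounds,
$$\psi_j(r,t)=\sum_{w\in\{0,1\}^j}\big(S_w(r)\otimes T_w(t)\big)\theta,$$
where all $S_w(r)$ and $T_w(t)$ have norm at most 1. This follows by induction. Write the speaker's isometry as $W_0\otimes|0\rangle+W_1\otimes|1\rangle$. For each value $i$ of the transmitted qubit, compose the speaker's operator with $W_i$ and append $|i\rangle$ to the listener's operator.

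The operator $\tilde T_w=|G|^{-m/2}\sum_tT_w(t)\otimes|t\rangle$ also has norm at most 1. The state (7) equals $\sum_wv_w$, where $v_w=(S_w(r)\otimes\tilde T_w)\theta$. By the Cauchy–Schwarz inequality, its density matrix is dominated by $2^j\sum_w|v_w\rangle\langle v_w|$.

Let $\theta_B$ be Bob's reduced state in $\theta$. Since $S_w(r)$ is a contraction, tracing out Alice gives
$$\rho_r\preceq\Omega:=2^j\sum_w\tilde T_w\theta_B\tilde T_w^{\dagger}.$$
This operator has trace at most $4^j$ and rank at most $2^{j+e}$. ∎

## Appendix B: Proof of Lemma 5

Write $u\approx_\delta v$ for $\|u-v\|\le\delta$. By Uhlmann's theorem and the Fuchs–van de Graaf inequality [28], purifications of $\sigma$ and $\sigma'$ in the same space can be brought within distance $\|\sigma-\sigma'\|_1^{1/2}$ by a unitary on the purifying register. Hence there are unitaries $U_j$ on Alice's side and $V_j$ on Bob's side such that
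$$U_j\Psi_j^{x_0,y_0}\approx_{\alpha_j}\Psi_j^{x,y_0},\qquad V_j\Psi_j^{x_0,y_0}\approx_{\beta_j}\Psi_j^{x_0,y}.$$
Let $\delta_j=\|\Psi_j^{x,y}-U_jV_j\Psi_j^{x_0,y_0}\|$. For $j=0$, unitaries on the input registers give $\alpha_0=\beta_0=\delta_0=0$.

Suppose Alice speaks in round $j$. Let $W$ be her isometry, controlled by her input register. It is the same for all cosets. The unitary $V_{j-1}$ commutes with both $W$ and $U_j$. Therefore
$$\begin{aligned}
\Psi_j^{x,y}&\approx_{\delta_{j-1}}V_{j-1}WU_{j-1}\Psi_{j-1}^{x_0,y_0}\approx_{\alpha_{j-1}}V_{j-1}\Psi_j^{x,y_0}\\
&\approx_{\alpha_j}V_{j-1}U_j\Psi_j^{x_0,y_0}=U_jWV_{j-1}\Psi_{j-1}^{x_0,y_0}\\
&\approx_{\beta_{j-1}}U_j\Psi_j^{x_0,y}\approx_{\beta_j}U_jV_j\Psi_j^{x_0,y_0}.
\end{aligned}$$
Thus $\delta_j\le\delta_{j-1}+\alpha_{j-1}+\alpha_j+\beta_{j-1}+\beta_j$. By symmetry, the same holds when Bob speaks. Summing over the rounds,
$$\|\Psi_c^{x,y}-U_c\Psi_c^{x_0,y}\|\le\delta_c+\beta_c\le2\sum_{j=1}^c(\alpha_j+\beta_j).$$

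Bob's final measurement, controlled by his input register, commutes with $U_c$. It therefore outputs 1 on these two unit vectors with probabilities $\pi(x,y)$ and $\pi(x_0,y)$. The difference of the probabilities is at most the distance between the vectors. ∎

## Appendix C: Proof of Lemma 3

We need four propositions. The first is the box inequality, which is $k$ applications of the Cauchy–Schwarz inequality.

**Proposition 1** ([20]). *Let $g$ be a real function on a product $A_1\times\dots\times A_k$ of finite sets. For each $j$, let $u_j$ be a complex function on this product that satisfies $|u_j|\le1$ and does not depend on the $j$-th argument. Then*
$$\Big|\mathbb E\,g\prod_ju_j\Big|^{2^k}\le\mathbb E\prod_{\omega\in\{0,1\}^k}g(a_{1,\omega_1},\dots,a_{k,\omega_k}),$$
*where all $a_{j,0},a_{j,1}\in A_j$ are independent and uniform.*

**Proposition 2** (Gluck [26]). *There is an absolute constant $C_1$ with the following property. If $S$ is a finite simple group of Lie type over $\mathbb F_q$, $\chi$ is a nontrivial irreducible complex character of $S$, and $1\ne z\in S$, then $|\chi(z)|/\chi(1)\le C_1/\sqrt q$.*

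Let $\nu=\begin{pmatrix}0&1\\0&0\end{pmatrix}$. On $\mathbb F_q^{12}=(\mathbb F_q^2\otimes\mathbb F_q^2)\oplus\mathbb F_q^8$, put
$$X_0=(\nu\otimes I)\oplus0,\qquad Y_0=(I\otimes\nu)\oplus0.$$
Call a pair of elements of $\mathrm{SL}_{12}(\mathbb F_q)$ *regular* if it is simultaneously conjugate in that group to $(I+X_0,I+Y_0)$.

**Proposition 3.** *Let $X,Y$ be $12\times12$ matrices with $X^2=Y^2=0$, $XY=YX\ne0$ and $\dim(\ker X\cap\ker Y)\ge9$. Then $(I+X,I+Y)$ is regular.*

*Proof.* Choose $v$ with $XYv\ne0$. The vectors $v,Xv,Yv,XYv$ are independent, as one sees by applying $XY$, $X$ and $Y$ to a linear relation. Their span meets $\ker X\cap\ker Y$ only in the line through $XYv$. They can therefore be completed to a basis by eight vectors of the common kernel. In this basis, suitably ordered, $X$ and $Y$ become $X_0$ and $Y_0$. Rescaling one of the eight vectors gives the change of basis determinant 1. ∎

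For $v=(v',v'')$ and $w=(w',w'')$ in $\mathbb F_q^{10}\times\mathbb F_q^{10}$, let $B(v,w)=v'\cdot w''$. The Heisenberg group $\mathcal H\le\mathrm{SL}_{12}(\mathbb F_q)$ consists of the matrices
$$[v,z]=\begin{pmatrix}1&v'^{\,T}&z\\0&I_{10}&v''\\0&0&1\end{pmatrix},\qquad[v,z_1][w,z_2]=[v+w,\ z_1+z_2+B(v,w)].$$
Its center is $Z=\{[0,z]:z\in\mathbb F_q\}$. Let
$$\mathcal P=\{(v,w):\ B(v,v)=B(w,w)=0,\ \ B(v,w)=B(w,v)\}.$$
A *random admissible pair* is $(g_1,g_2)=([v,z_1],[w,z_2])$, where $(v,w)\in\mathcal P$ and $z_1,z_2\in\mathbb F_q$ are independent and uniform. Its two elements commute. The next proposition is proved in Appendix D.

**Proposition 4.** *A random admissible pair is regular with probability at least $1-2/q$. Moreover, for every $\phi:\mathcal H\to[-1,1]$,*
$$\mathbb E\,\phi(g)\phi(gg_1)\phi(gg_2)\phi(gg_1g_2)\le\mathbb E\,\phi(g)\phi(gz)+1/q,$$
*where $g\in\mathcal H$ and $z\in Z$ are uniform, independent of each other and of the pair.*

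*Proof of Lemma 3.*

**Step 1: a tower of subgroups.** Define
$$W_1=\mathbb F_q^2,\qquad W_{j+1}=(W_j\otimes\mathbb F_q^2)\oplus\mathbb F_q^{4\dim W_j}.$$
Then $\dim W_j=2\cdot6^{j-1}$. Let $G_j=\mathrm{SL}(W_j)$, so that $G_k=G$. Embed $G_j$ in $G_{j+1}$ by $g\mapsto(g\otimes I)\oplus I$. Since $\ell$ is odd, $q-1$ is coprime to 6, and so $G_j$ is simple for $j\ge2$.

Define
$$A_1=\{I+\lambda\nu:\lambda\in\mathbb F_q\}\le G_1,\qquad A_{j+1}=\{(I\otimes(I+\lambda\nu))\oplus I:\lambda\in\mathbb F_q\}\le G_{j+1}.$$
Every element of these groups squares to the identity, and $A_{j+1}$ commutes elementwise with $G_j$. In particular, $A_1,\dots,A_k$ commute with one another.

**Step 2: nulling all shifts but one.** Let $f_{s^*}$ be the real function with mean zero. Choose a basis $\xi_1,\dots,\xi_k$ of the linear forms on $\mathbb F_2^k$ with $\xi_j(s^*)=1$ for all $j$. Every $s\ne s^*$ then has $\xi_j(s)=0$ for some $j$.

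For $a_j\in A_j$, define $\hat a_j\in G^m$ by $(\hat a_j)_p=a_j^{\xi_j(p)}$. If $\xi_j(s)=0$, then $\hat a_j\in H_s$. Hence, for each $s\ne s^*$, the value $f_s(r\hat a_1\cdots\hat a_k)$ is independent of at least one $a_j$.

Replace $r$ by $r\hat a_1\cdots\hat a_k$, which is still uniform. Apply Proposition 1 for each fixed $r$, and Jensen's inequality in $r$. Then put $h_j=a_{j,0}^{-1}a_{j,1}$ and absorb the $\hat a_{j,0}$ into $r$. This gives
$$\Big|\mathbb E\prod_sf_s\Big|^m\le\mathbb E_r\,\mathbb E_{h_j\in A_j}\prod_{\omega\in\{0,1\}^k}f_{s^*}\big(r\hat h_1^{\omega_1}\cdots\hat h_k^{\omega_k}\big). \tag{11}$$

Let $J=\ker\xi_1$, which contains one point of each pair $\{p,p+s^*\}$. Put $\mathbf G=G^J$ and $\mathbf G_j=G_j^J$, and embed $G$ diagonally in $\mathbf G$. The elements
$$x=(r_{p+s^*})_{p\in J},\qquad y=(r_p^{-1})_{p\in J}$$
are independent and uniform on $\mathbf G$. By (2), $f_{s^*}(r)=f(xy)$ for some $f:\mathbf G\to[-1,1]$ with mean zero.

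For commuting $h_1,\dots,h_i\in\mathbf G$, write $h^\omega=h_1^{\omega_1}\cdots h_i^{\omega_i}$ and define
$$\Lambda(h_1,\dots,h_i)=\mathbb E_{x,y\in\mathbf G}\prod_{\omega\in\{0,1\}^i}f(xh^\omega y).$$
In (11), we have $h_j=h_j^{-1}$, and exactly one of $\xi_j(p)$ and $\xi_j(p+s^*)$ equals 1. Hence the factor indexed by $\omega$ equals $f(xh^\omega y)$. The right side of (11) is therefore
$$\Delta_1:=\mathbb E_{h_j\in A_j}\Lambda(h_1,\dots,h_k).$$

**Step 3: properties of $\Lambda$.** We have $|\Lambda|\le1$, and $\Lambda$ is unchanged when its arguments are conjugated simultaneously.

Let $L\le\mathbf G$ commute with every entry of a commuting tuple $\mathbf a$, which may be empty. Put $\phi_{x,y}(g)=\prod_\omega f(xg\mathbf a^\omega y)$. For commuting $g_1,\dots,g_i\in L$, replacing $x$ by $xg$ gives
$$\Lambda(g_1,\dots,g_i,\mathbf a)=\mathbb E_{x,y}\,\mathbb E_{g\in L}\prod_{\omega\in\{0,1\}^i}\phi_{x,y}(gg_1^{\omega_1}\cdots g_i^{\omega_i}). \tag{12}$$
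In particular, for every subgroup $L'\le L$,
$$\mathbb E_{h\in L'}\Lambda(h,\mathbf a)=\mathbb E_{x,y}\,\mathbb E_{g\in L}\big(\mathbb E_{h\in L'}\phi_{x,y}(gh)\big)^2.$$
Jensen's inequality now yields
$$0\le\mathbb E_{h\in L}\Lambda(h,\mathbf a)\le\mathbb E_{h\in L'}\Lambda(h,\mathbf a). \tag{13}$$

**Step 4: lowering the order.** For $2\le j\le k$, define
$$\Delta_j=\mathbb E\,\Lambda(g,h_{j+1},\dots,h_k),$$
where $g\in\mathbf G_j$ and the $h_i\in A_i$ are independent and uniform. Then $\Delta_k=(\mathbb Ef)^2=0$. We claim that
$$\Delta_j\le\Delta_{j+1}+10/q+C_1/\sqrt q,\qquad1\le j<k. \tag{14}$$

Write $W_j=\mathbb F_q^d\otimes\mathbb F_q^2$, so that $W_{j+1}=\mathbb F_q^d\otimes\mathbb F_q^{12}$. Embed $\mathrm{SL}_{12}(\mathbb F_q)$ in $G_{j+1}$ by $g\mapsto I_d\otimes g$. Under this embedding, $\{I+\mu Y_0\}$ is $A_{j+1}$. Also, $\{I+\lambda X_0\}$ is a subgroup of $G_j$, and it equals $A_1$ when $j=1$.

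Let $\mathbf a=(h_{j+2},\dots,h_k)$. Its entries commute with $\mathbf G_{j+1}$. Hence, for fixed $\mathbf a$, the value $\Lambda(g_1,g_2,\mathbf a)$ is the same for all regular pairs $(g_1,g_2)$. With every expectation also taken over $\mathbf a$,
$$\begin{aligned}
\Delta_j&\overset{(a)}\le\mathbb E_{\lambda,\mu}\,\Lambda(I+\lambda X_0,\ I+\mu Y_0,\ \mathbf a)\\
&\overset{(b)}\le\mathbb E_{\text{admissible}}\,\Lambda(g_1,g_2,\mathbf a)+8/q\\
&\overset{(c)}\le\mathbb E_{z\in Z}\,\Lambda(z,\mathbf a)+9/q,
\end{aligned} \tag{15}$$
where

- (a) follows from (13), and is an equality for $j=1$;
- (b) holds because $|\Lambda|\le1$ and both random pairs are regular with probability at least $1-2/q$, by Propositions 3 and 4;
- (c) follows from (12) with $L=\mathcal H$, and Proposition 4.

Now fix $1\ne z\in Z$. By conjugation invariance,
$$\Lambda(z,\mathbf a)=\mathbb E_{\gamma\in\mathbf G_{j+1}}\Lambda(\gamma z\gamma^{-1},\mathbf a).$$
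By Schur's lemma, averaging right translation over this conjugacy class acts on each isotypic component of $L^2(\mathbf G_{j+1})$ as the scalar $\chi(z)/\chi(1)$.

A nontrivial irreducible character of $\mathbf G_{j+1}$ is a product of irreducible characters of $G_{j+1}$, at least one of which is nontrivial. Every coordinate of the diagonal element $z$ differs from 1. So Proposition 2 bounds the modulus of the scalar by $C_1/\sqrt q$. Using (12) with $L=\mathbf G_{j+1}$, we obtain
$$\Lambda(z,\mathbf a)\le\mathbb E_{x,y}\big(\mathbb E_{g\in\mathbf G_{j+1}}\phi_{x,y}(g)\big)^2+\frac{C_1}{\sqrt q}=\mathbb E_{g\in\mathbf G_{j+1}}\Lambda(g,\mathbf a)+\frac{C_1}{\sqrt q}.$$
The right side is nonnegative, and the case $z=1$ contributes at most $1/q$ to (15). This proves (14).

Summing (14) over $j$ gives $\Delta_1\le(C_1+10)k/\sqrt q$. Together with (11), this proves Lemma 3 with $C_0=C_1+10$. ∎

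## Appendix D: Proof of Proposition 4

Let $v,w$ be independent and uniform on $\mathbb F_q^{20}$. For fixed $v',w'$, membership in $\mathcal P$ is given by three homogeneous linear equations in $v'',w''$. Hence
$$\Pr[(v,w)\in\mathcal P]\ge q^{-3}. \tag{16}$$

If $v',w'$ are linearly independent, the four values $B(v,v),B(w,w),B(v,w),B(w,v)$ are independent and uniform. The probability that all four vanish is therefore at most $q^{-4}+q^{-9}+q^{-10}\le2q^{-4}$. By (16), a random admissible pair has $B(v,w)\ne0$ with probability at least $1-2/q$.

In that case, put $X=g_1-I$ and $Y=g_2-I$. Then $X^2=Y^2=0$, and $XY=YX$ has the nonzero entry $B(v,w)$ in its top right corner. The common kernel contains every vector whose last coordinate is zero and whose middle part is orthogonal to $v'$ and $w'$. It thus has dimension at least 9, and Proposition 3 gives the first assertion.

For the second assertion, let $\kappa(z)=(-1)^{\operatorname{Tr}z}$, where $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ is the trace. Expand
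$$\phi([u,z])=\sum_{\lambda\in\mathbb F_q}\phi_\lambda(u)\kappa(\lambda z),$$
where each $\phi_\lambda$ takes values in $[-1,1]$. Averaging over the central coordinates of $g,g_1,g_2$ forces the four frequencies to be equal. Since the characteristic is 2, the left side of the desired inequality becomes $\sum_\lambda T_\lambda$, where
$$T_\lambda=\mathbb E_u\,\mathbb E_{(v,w)\in\mathcal P}\ \phi_\lambda(u)\phi_\lambda(u+v)\phi_\lambda(u+w)\phi_\lambda(u+v+w)\,\kappa(\lambda B(v,w)).$$
By Hölder's inequality,
$$T_0\le\mathbb E\phi_0^4\le\mathbb E\phi_0^2=\mathbb E\,\phi(g)\phi(gz).$$

Now let $\lambda\ne0$. We have
$$\mathbf 1[B(v,w)=B(w,v)]=\mathbb E_{\mu\in\mathbb F_q}\kappa\big(\mu(B(v,w)+B(w,v))\big).$$
Fix $u$ and $\mu$, and absorb the conditions $B(v,v)=0$ and $B(w,w)=0$ into functions of $v$ and of $w$. By (16), $|T_\lambda|$ is at most $q^3$ times the largest modulus of an expression
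$$S=\mathbb E_{v,w\in\mathbb F_q^{20}}\ b_1(v)b_2(w)b_3(v+w)\,\kappa(B'(v,w)).$$
Here the $b_i$ take values in $[-1,1]$, and $B'(v,w)=\lambda B(v,w)+\mu(B(v,w)+B(w,v))$.

The Cauchy–Schwarz inequality in $v$ gives
$$S^2\le\mathbb E_{v,w,\tilde w}\ b_2(w)b_2(\tilde w)b_3(v+w)b_3(v+\tilde w)\,\kappa(B'(v,w+\tilde w)).$$
Substitute $v=y+w+\tilde w$. For fixed $y$, the expression is a bounded function of $w$, times a bounded function of $\tilde w$, times
$$\kappa\big(B'(w,\tilde w)+B'(\tilde w,w)\big)=\kappa\big(\lambda(B(w,\tilde w)+B(\tilde w,w))\big).$$

The bilinear form on the right is nondegenerate on $\mathbb F_q^{20}$. This $\pm1$ matrix therefore has orthogonal rows, and its operator norm is $q^{10}$. Both bounded functions have modulus at most 1, so $S^2\le q^{-10}$.

Hence $|T_\lambda|\le q^3q^{-5}=q^{-2}$, and the terms with $\lambda\ne0$ sum to at most $1/q$. ∎
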